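\documentclass[12pt]{amsart}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\inv}{^{-1}}
\newcommand{\abs}[1]{\vert #1\vert}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\F}{\mathbf F}
\newcommand{\dist}{\operatorname{dist}}

\title[Subgroups of Automatic Groups]{An Isoperimetric Alternative for
Subgroups of Automatic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finitely generated subgroup of an automatic group of finite
cohomological dimension either is virtually nilpotent or satisfies the
isoperimetric inequality of a nonamenable group up to a factor which
grows more slowly than every iterated logarithm.
\end{abstract}

\maketitle

\section{Introduction} %%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

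Very little is known about which groups occur as subgroups of
automatic groups. Even the case of the solvable group $\langle a,t\mid
tat\inv=a^2\rangle$ appears on the standard list of open
problems~\cite[Problem~H9]{BMS}. We prove an alternative which applies
to every subgroup of a finite dimensional automatic group. It
classifies, up to nilpotence, all the finitely generated amenable
subgroups except possibly some with enormous F{\o}lner sets.

The theory of automatic groups is developed in~\cite{E+} and surveyed
in~\cite{Re}. Gilman~\cite{Gi} translates automatic structures which
are prefix closed and have uniqueness into conditions on free
generators for the relations of the group. We too begin with a combing
and its fellow traveler property, but we use it to fill cycles of
every dimension. Prefix closure is not required.

\begin{theorem}\label{alternative} Let $G$ be a finite dimensional
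  automatic group. There are constants $K$ and $M$ such that each
  subgroup $H$ of $G$ satisfies exactly one of the following
  conditions.
  \begin{enumerate}
  \item\label{thin} $\abs{H\cap B(r)}<(2r)^M$ for all integers $r\ge
  1$, and every finitely generated subgroup of $H$ is virtually
  nilpotent.
  \item\label{thick} There is a finite set $S\subset H$ such that for
  all nonempty finite $F\subset H$
  \[
  \abs{SF}\ge \bigl(1+K^{-\log^*\abs F}\bigr)\abs F .
  \]
  \end{enumerate}
\end{theorem}

Here $B(r)$ is the ball of radius $r$ in $G$, and finite dimensional
means of finite cohomological dimension over some field. Every group
acting properly on a finite dimensional contractible complex
qualifies, and we know of no automatic group which does not. Define
$T_0=1$ and $T_{j+1}=2^{T_j}$. Then $\log^* x$ is the least $j$ with
$x\le T_j$. The function $K^{\log^* x}$ grows more slowly than every
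iterated logarithm. If it were replaced by a constant,
condition~(\ref{thick}) would say that $H$ is not amenable.

\begin{theorem}\label{nilpotent} A finitely generated subgroup $H$ of a
  finite dimensional automatic group $G$ is virtually nilpotent if it
  satisfies any one of the following conditions.
  \begin{enumerate}
  \item\label{elementary} $H$ is elementary amenable; for example $H$
  is solvable.
  \item\label{folner} $H$ is amenable, and its F{\o}lner function is
  bounded by a tower of exponentials of fixed height.
  \item\label{growth} The growth function of $H$ is eventually at most
  $\exp(n/\ell(n))$ for some iterated logarithm $\ell$.
  \end{enumerate}
  If $G$ is biautomatic, then $H$ is virtually abelian in each case.
\end{theorem}

Both theorems are consequences of the next one, which says that every
sufficiently large subset of a ball expands. Polynomial combings are
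defined in the next section. Automatic groups have them, and so do
CAT(0) and semihyperbolic groups.

\begin{theorem}\label{expansion} Let $G$ have a polynomial combing and
  have cohomological dimension at most $d$ over some field. Put
  $K=2^{d+2}$. There is a constant $M\ge 4K$ with the following
  property. If $r$ is a positive integer, $S=S\inv\subset B(r)$, and
  $\abs S\ge (2r)^M$, then for all nonempty finite $F\subset G$
  \[
  \log\frac{\abs{SF}}{\abs F}\ge \frac{\log\abs S}{2K^{1+\log^*\abs F}}.
  \]
\end{theorem}

The closest earlier results known to us assume more about $G$.
Polycyclic subgroups of biautomatic groups are virtually
abelian~\cite{GS}, and likewise for semihyperbolic groups~\cite{AB}.
Amenable subgroups of CAT(0) groups are virtually abelian~\cite{AdB}.
Amenable subgroups of groups with the rapid decay property have
polynomial growth~\cite{Jo}, but rapid decay is not known for automatic
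groups. Kropholler~\cite{Kr} bounds the orders of finite subgroups in
groups of type $FP_\infty$ and finite rational dimension.

The proof of Theorem~\ref{expansion} alternates between two operations
on almost invariant measures. The first uses the combing and the
dimension of $G$ to turn a measure of radius $D$ into one which is
concentrated on polynomially many points. The second uses a random
walk to turn a measure concentrated on $N$ points into one of radius
about $\log N$. Each round takes a logarithm at the cost of a fixed
factor in the degree of invariance.

The ingredients have well known antecedents. Filling cycles by means
of a combing goes back to~\cite{Al} and~\cite[Chapter~10]{E+}.
Lemma~\ref{lebesgue} is a coarse form of Lebesgue's covering theorem,
and its application to random points resembles the topological center
point and overlap theorems~\cite{Ka,Gr2}. Equivariant centers with
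polynomially many possible positions are used to prove rapid decay
in~\cite{CR,Sa}. Lemma~\ref{averaging} is a standard comparison of
eigenvalues with return probabilities; see~\cite{CG}.

Our results fall short of a complete answer in three respects. We do
not remove the hypothesis on dimension. We do not exclude amenable
subgroups whose F{\o}lner functions outgrow every tower of fixed
height. Finally, when $G$ is not biautomatic, we do not show that its
nilpotent subgroups are virtually abelian.

\section{Preliminary Definitions and Results} %%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Combings} %%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix a finite generating set for $G$ closed under inverses. The word
length of $g$ is $\abs g$, the left invariant word metric is
$\dist(g,g')=\abs{g\inv g'}$, and $B(r)=\set{g \mid \abs g\le r}$.
Logarithms are natural unless a base is indicated.

\begin{definition}\label{combing} A polynomial combing of $G$ assigns
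  to each $g\in G$ a sequence $\sigma_0(g),\sigma_1(g),\ldots$ in $G$
  so that for some positive integer $\kappa$ and all $g$, $g'$ and $t$
  \begin{enumerate}
  \item $\sigma_0(g)=1$, and $\sigma_t(g)=g$ whenever $t\ge (\abs
  g+2)^\kappa$;
  \item $\dist(\sigma_t(g),\sigma_{t+1}(g))\le 1$;
  \item $\dist(\sigma_t(g),\sigma_t(g'))\le \kappa\dist(g,g')$.
  \end{enumerate}
\end{definition}

\begin{lemma}\label{automatic} Every automatic group has a polynomial
  combing.
\end{lemma}

\begin{proof} By~\cite[Theorem~2.5.1]{E+} there is an automatic
  structure with uniqueness. Let $\sigma_t(g)$ be the image in $G$ of
  the prefix of length $t$ of the word representing $g$, or $g$ itself
  if the word is shorter than $t$. The fellow traveler
  property~\cite[Lemma~2.3.2]{E+} gives the third condition for adjacent
  $g$ and $g'$, and the triangle inequality gives it in general. The
  words representing adjacent elements differ in length by a bounded
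  amount~\cite[Lemma~2.3.9]{E+}. Thus the length of the word
  representing $g$ is at most linear in $\abs g$.
\end{proof}

\subsection{Chains} %%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix a field $\F$. Let $C_j$ be the vector space over $\F$ with basis
$G^{j+1}$, and let
\[
\partial(g_0,\ldots,g_j)=\sum_{i=0}^j(-1)^i(g_0,\ldots,
\widehat{g_i},\ldots,g_j).
\]
With $G$ acting diagonally on the left, $C_*$ is the standard free
resolution of $\F$ over $\F G$. The terms of a chain are the tuples
occurring in it with nonzero coefficient. Its support is the set of
entries of its terms, and its mesh is the largest distance between two
entries of the same term. A chain of degree $0$ is called a cycle if
the sum of its coefficients is zero.

\begin{lemma}\label{cone} Suppose $G$ has a polynomial combing. Let
  $z\in C_j$ be a cycle with at most $N$ terms, with mesh at most
  $\rho$, and with support in $B(D)$, where $D$ is an integer. Put
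  $T=(D+2)^\kappa$. Then $z$ is the boundary of a chain with at most
  $(j+1)NT+1$ terms, with mesh at most $\kappa\rho+1$, and with support
  in $B(T)$.
\end{lemma}

\begin{proof} Each map $\sigma_t:G\to G$ induces a chain map, which we
  denote by the same symbol. The usual prism operator
  \[
  p_t(g_0,\ldots,g_j)=\sum_{i=0}^j(-1)^i\bigl(\sigma_t(g_0),\ldots,
  \sigma_t(g_i),\sigma_{t+1}(g_i),\ldots,\sigma_{t+1}(g_j)\bigr)
  \]
  satisfies $\partial p_t+p_t\partial=\sigma_{t+1}-\sigma_t$. As
  $\sigma_T$ is the identity on $B(D)$, the boundary of
  $\sum_{t<T}p_t(z)$ is $z-\sigma_0(z)$. The cycle $\sigma_0(z)$ is
  supported at $1$, so it is the boundary of a multiple of
  $(1,\ldots,1)$. The three bounds can be read off from
  Definition~\ref{combing}.
\end{proof}

\subsection{Dimension} %%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{definition} $G$ has dimension at most $d$ over $\F$ if the
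  trivial $\F G$-module $\F$ has a projective resolution which vanishes
  in degrees greater than $d$.
\end{definition}

\begin{lemma}\label{homotopy} If $G$ has dimension at most $d$ over
  $\F$, there are $\F G$-linear maps $h:C_j\to C_{j+1}$ such that
  $c=\partial h(c)+h(\partial c)$ for all $c\in C_{d+1}$. For each
  $\rho$ there is a constant $R$ such that if $c\in C_d$ has mesh at
  most $\rho$, then the support of $h(c)$ lies within distance $R$ of
  the support of $c$.
\end{lemma}

\begin{proof} Any two projective resolutions are chain homotopy
  equivalent \cite[Chapter~I, Section~7]{Br}. Thus the identity map of
  $C_*$ is homotopic over $\F G$ to a chain map which factors through a
  resolution of length $d$. That chain map is zero in degree $d+1$,
  and we take $h$ to be the homotopy. The second assertion holds
  because the tuples in $G^{d+1}$ of mesh at most $\rho$ fall into
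  finitely many orbits under $G$.
\end{proof}

\subsection{Averaging operators} %%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

All functions on $G$ considered in this subsection are real valued and
finitely supported. We write $\ip f{f'}$ for the usual inner product,
$\norm f$ for the corresponding norm, and $\norm f_1=\sum_y\abs{f(y)}$.
A unit vector is a function with $\norm f=1$. The translate $gf$ is
defined by $(gf)(y)=f(g\inv y)$, and $\delta_g$ is the characteristic
function of $\set g$.

Let $r$ be a positive integer and $S=S\inv$ a nonempty subset of
$B(r)$. The operator
\[
Pf=\frac 1{\abs S}\sum_{s\in S}sf
\]
is symmetric, has norm at most $1$, and commutes with right
translations. For each positive integer $t$ let $P_t$ be the finite
matrix obtained by restricting the rows and columns of $P$ to $B(rt)$.
This matrix is not zero, so its operator norm may be written
$e^{-\beta(t)}$ with $0\le\beta(t)<\infty$.

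\begin{lemma}\label{averaging} Let $t$ be a positive integer.
\begin{enumerate}
\item\label{perron} Some nonnegative unit vector $f$ supported in
  $B(rt)$ satisfies $\ip{Pf}f=e^{-\beta(t)}$.
\item\label{once} $\norm{Pf}\le \norm f_1\abs S^{-1/2}$ for every $f$.
\item\label{walk} $\norm{Pf}\le \norm f_1^{1/t}e^{-\beta(t)}$ for every
  unit vector $f$.
\end{enumerate}
\end{lemma}

\begin{proof} The norm of the symmetric matrix $P_t$ is the maximum of
  $\abs{\ip{P_tf}f}$ over unit vectors. Since the entries of $P_t$ are
  nonnegative, replacing $f$ by its absolute value does not decrease
  this quantity. This proves~(\ref{perron}).

  As $P$ commutes with right translations,
  $\norm{P^t\delta_g}=\norm{P^t\delta_1}$ for all $g$. Therefore
  \[
  \norm{P^tf}\le\norm f_1\norm{P^t\delta_1}.
  \]
  When $t=1$ this is~(\ref{once}). For $i\le t$ the function
  $P^i\delta_1$ is supported in $B(rt)$. Hence
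  $P^t\delta_1=P_t^t\delta_1$, which has norm at most $e^{-t\beta(t)}$.
  On the other hand Jensen's inequality, applied to the spectral
  measure of the positive operator $P^2$ at the unit vector $f$, gives
  \[
  \norm{P^tf}^2=\ip{P^{2t}f}f\ge\ip{P^2f}f^t=\norm{Pf}^{2t}.
  \]
  Combining these inequalities proves~(\ref{walk}).
\end{proof}

\section{Finding Centers} %%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section and the next $G$ has a polynomial combing and has
dimension at most $d$ over $\F$. Put $n=d+1$ and $k=2^n$. We will
assign a center to each $k$-tuple of elements of $G$. The assignment
will commute with left translation, and the center of a random tuple
will be confined, for the most part, to a set of polynomial size.

A $j$-cube is an arbitrary function $x:\set{0,1}^j\to G$. For $1\le
i\le j$ and $e\in\set{0,1}$, the $(j-1)$-cube $\partial_i^ex$ is
obtained by setting the $i$th coordinate equal to $e$. The faces of
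$x$ are $x$ itself and the cubes obtained from it by repeating this
operation. Left multiplication gives a free action of $G$ on the set
of $j$-cubes.

\begin{lemma}\label{filling} For each $j$-cube $x$ with $j\le n$ there
  is a chain $\theta(x)\in C_j$ such that the following conditions
  hold.
  \begin{enumerate}
  \item If $x$ is a $0$-cube with value $g$, then $\theta(x)=(g)$.
  \item $\theta(gx)=g\theta(x)$ for all $g\in G$.
  \item\label{boundary} If $j\ge 1$, then $\partial\theta(x)=
  \sum_{i=1}^j(-1)^i\bigl(\theta(\partial_i^0x)-
  \theta(\partial_i^1x)\bigr)$.
  \item The mesh of $\theta(x)$ is bounded independently of $x$.
  \item If $x$ takes values in $B(D)$, then the number of terms of
  $\theta(x)$ and the lengths of the elements in its support are
  bounded by a fixed polynomial in $D$.
  \end{enumerate}
\end{lemma}

\begin{proof} Use induction on $j$, starting with the first condition.
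  Suppose $j\ge 1$ and $x(0,\ldots,0)=1$. The right hand side
  of~(\ref{boundary}) is a cycle. For $j=1$ its coefficients sum to
  zero, and for $j\ge2$ each face of codimension two contributes to its
  boundary twice with opposite signs. By induction this cycle has
  bounded mesh, and both its number of terms and the radius of its
  support are polynomially bounded. Take $\theta(x)$ to be the chain
  supplied by Lemma~\ref{cone}. Every other $j$-cube is uniquely a
  translate of one of these, and the second condition defines $\theta$
  on it. If $x$ takes values in $B(D)$, then $x(0,\ldots,0)\inv x$
  takes values in $B(2D)$, so the bounds remain polynomial.
\end{proof}

Let $\rho$ bound the mesh of all the chains $\theta(x)$, and choose $R$
for this $\rho$ by Lemma~\ref{homotopy}. For each $d$-cube $y$ define
$A(y)$ to be the set of elements of $G$ within distance $R$ of the
support of $\theta(y')$ for some face $y'$ of $y$. Then $A(gy)=gA(y)$.
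By Lemma~\ref{filling} there is a positive integer $m$ such that
\begin{equation}\label{volume}
\sqrt n\,\abs{A(y)}\le(2D)^m
\end{equation}
whenever $D\ge1$ and $y$ takes values in $B(D)$.

\begin{lemma}\label{lebesgue} For each $n$-cube $x$ there is an $i$
  such that $A(\partial_i^0x)$ and $A(\partial_i^1x)$ intersect.
\end{lemma}

\begin{proof} Suppose there is no such $i$. Let $f_i:G\to\F$ be the
  characteristic function of $A(\partial_i^1x)$. Then $f_i$ has the
  constant value $e$ on $A(\partial_i^ex)$.

  Define cochains $\omega_j$ of degree $j$ for $0\le j\le n$. Let
  $\omega_0$ be the constant function $1$. For $j\ge 1$ let $\omega_j$
  be the coboundary of the cochain
  \[
  \psi_j(g_0,\ldots,g_{j-1})=f_{n-j+1}(g_0)\,
  \omega_{j-1}(g_0,\ldots,g_{j-1}).
  \]
  Each $\omega_j$ is a cocycle, and the product rule for coboundaries
  gives
  \[
  \omega_j(g_0,\ldots,g_j)=\prod_{l=1}^j\bigl(f_{n-j+l}(g_l)-
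  f_{n-j+l}(g_{l-1})\bigr).
  \]
  In particular $\omega_j$ vanishes on any chain on whose support one
  of the functions $f_{n-j+1},\ldots,f_n$ is constant.

  Let $x_j$ be the face of $x$ obtained by setting the first $n-j$
  coordinates equal to $1$. We claim that $\omega_j(\theta(x_j))=1$.
  This is clear for $j=0$. For $j\ge 1$
  \[
  \omega_j(\theta(x_j))=\psi_j(\partial\theta(x_j))=\sum_{l=1}^j(-1)^l
  \bigl(\psi_j(\theta(\partial_l^0x_j))-
  \psi_j(\theta(\partial_l^1x_j))\bigr).
  \]
  Since $\partial_l^ex_j$ is a face of $\partial_{n-j+l}^ex$, the
  function $f_{n-j+l}$ equals $e$ on the support of
  $\theta(\partial_l^ex_j)$. If $l\ge2$, then $\omega_{j-1}$ vanishes on
  every term of this chain, and so does $\psi_j$. If $l=1$ and $e=0$,
  then $\psi_j$ vanishes because $f_{n-j+1}$ does. What remains is
  $\psi_j(\theta(x_{j-1}))=\omega_{j-1}(\theta(x_{j-1}))$, and the claim
  follows by induction. Thus $\omega_n(\theta(x))=1$.

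  Now apply Lemma~\ref{homotopy} to write $\theta(x)=\partial
  h(\theta(x))+h(\partial\theta(x))$. The cocycle $\omega_n$ vanishes on
  the first summand. The second is a signed sum of the chains
  $h(\theta(\partial_i^ex))$. By the choice of $R$ such a chain is
  supported in $A(\partial_i^ex)$, where $f_i$ is constant. Hence
  $\omega_n(\theta(x))=0$, which is a contradiction.
\end{proof}

For each $n$-cube $x$ with $x(0,\ldots,0)=1$ use Lemma~\ref{lebesgue}
to choose an element $\gamma(x)$ lying in $A(\partial_i^0x)\cap
A(\partial_i^1x)$ for some $i$. Extend $\gamma$ to all $n$-cubes by the
rule $\gamma(gx)=g\gamma(x)$. The same property then holds for every
$n$-cube. We call $\gamma(x)$ the center of $x$.

\begin{lemma}\label{concentration} Let $D\ge1$, and let $f$ be a
  nonnegative unit vector supported in $B(D)$. There is a finitely
  supported nonnegative unit vector $f'$ such that $\norm{f'}_1\le
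  (2D)^m$ and $\ip{gf'}{f'}\ge\ip{gf}f^k$ for all $g\in G$.
\end{lemma}

\begin{proof} Choose the $k$ values of an $n$-cube $x$ independently
  according to the probability distribution $f^2$. Let $\nu$ be the
  resulting distribution on $n$-cubes, let $\mu$ be the distribution of
  $\gamma(x)$, and put $f'=\sqrt\mu$.

  All the $d$-cubes $\partial_i^ex$ have the same distribution. Write
  $\varphi(a)$ for the probability that $a\in A(\partial_i^ex)$. The
  cubes $\partial_i^0x$ and $\partial_i^1x$ are independent, because
  they are restrictions of $x$ to disjoint sets. If $\gamma(x)=a$, then
  $a$ lies in both $A(\partial_i^0x)$ and $A(\partial_i^1x)$ for one of
  the $n$ values of $i$. Consequently $\mu(a)\le n\varphi(a)^2$. The
  sum of all the $\varphi(a)$ is the expected size of
  $A(\partial_i^ex)$, so~(\ref{volume}) yields
  \[
  \norm{f'}_1\le\sqrt n\sum_a\varphi(a)\le(2D)^m.
  \]

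  Since $\gamma$ commutes with translation, $\mu(g\inv a)$ is the sum of
  $\nu(g\inv x)$ over all $x$ with $\gamma(x)=a$. Apply the
  Cauchy--Schwarz inequality to each fiber of $\gamma$ to obtain
  \[
  \ip{gf'}{f'}=\sum_a\sqrt{\mu(g\inv a)\mu(a)}\ge
  \sum_x\sqrt{\nu(g\inv x)\nu(x)}=\ip{gf}f^k.\qedhere
  \]
\end{proof}

\section{Finding Expansion} %%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now prove Theorem~\ref{expansion}. Notice that $K=2k$. With $m$ as
in~(\ref{volume}) set
\[
M=4Km(d+4).
\]
Let $S=S\inv\subset B(r)$ have at least $(2r)^M$ elements, and put
$\lambda=\log\abs S$. Thus
\begin{equation}\label{large}
\log 2\le\log(2r)\le \lambda/M.
\end{equation}
Define $P$ and $\beta$ from $S$ and $r$ as in Section~2.4.

\begin{lemma}\label{recursion} For all positive integers $t$ and $u$
  \begin{align}
  k\beta(u)&\ge \frac\lambda2-m\log(2ru),\label{start}\\
  k\beta(u)&\ge \beta(t)-\frac mt\log(2ru).\label{step}
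  \end{align}
\end{lemma}

\begin{proof} By Lemma~\ref{averaging}(\ref{perron}) there is a
  nonnegative unit vector $f$ supported in $B(ru)$ with
  $\ip{Pf}f=e^{-\beta(u)}$. Let $f'$ be obtained from $f$ by
  Lemma~\ref{concentration}. Then $\norm{f'}_1\le(2ru)^m$. The numbers
  $\ip{sf}f$ are nonnegative, so by convexity of the $k$th power
  \[
  \norm{Pf'}\ge\ip{Pf'}{f'}\ge\frac1{\abs S}\sum_{s\in S}\ip{sf}f^k
  \ge\ip{Pf}f^k=e^{-k\beta(u)}.
  \]
  Now apply parts~(\ref{once}) and~(\ref{walk}) of
  Lemma~\ref{averaging} to $f'$ and take logarithms.
\end{proof}

The point of~(\ref{step}) is that $u$ may be exponentially larger than
$t$. Put $u_j=K^jT_j$, where $T_j$ is the tower defined in the
introduction.

\begin{lemma}\label{tower} $\beta(u_j)\ge\lambda/(2K^{j+1})$ for all
  $j\ge0$.
\end{lemma}

\begin{proof} As $u_0=1$, inequalities~(\ref{start}) and~(\ref{large})
  give
  \[
  k\beta(u_0)\ge\frac\lambda2-\frac{m\lambda}M\ge\frac\lambda4.
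  \]
  This is the assertion for $j=0$. Assume it holds for $j$. Since
  $T_j\ge j+1$,
  \[
  1+\log_2u_{j+1}=1+(j+1)(d+2)+T_j\le(d+4)T_j.
  \]
  It follows from~(\ref{large}) and the choice of $M$ that
  \[
  m\log(2ru_{j+1})\le\frac{m\lambda}M(1+\log_2u_{j+1})
  \le\frac{\lambda T_j}{4K}.
  \]
  Take $t=u_j$ and $u=u_{j+1}$ in~(\ref{step}) to get
  \[
  k\beta(u_{j+1})\ge\frac\lambda{2K^{j+1}}-\frac\lambda{4K^{j+1}}
  =\frac\lambda{4K^{j+1}}.
  \]
  Dividing by $k=K/2$ completes the induction.
\end{proof}

Let $F\subset G$ be finite and nonempty, and put $j=\log^*\abs F$. Take
$f$ to be the unit vector which equals $\abs F^{-1/2}$ on $F$ and
vanishes elsewhere. Then $\norm f_1=\norm{Pf}_1=\abs F^{1/2}$, and $Pf$
is supported in $SF$. By the Cauchy--Schwarz inequality
$\norm{Pf}^2\ge\abs F/\abs{SF}$. Lemma~\ref{averaging}(\ref{walk}) with
$t=u_j$ now shows that
\[
\log\frac{\abs{SF}}{\abs F}\ge2\beta(u_j)-\frac{\log\abs F}{u_j}.
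\]
As $\log\abs F\le T_j$, the last term is at most $K^{-j}$. Also
$\lambda\ge M\log2\ge2K$. We conclude from Lemma~\ref{tower} that
\[
\log\frac{\abs{SF}}{\abs F}\ge\frac\lambda{K^{j+1}}-\frac1{K^j}
\ge\frac\lambda{2K^{j+1}},
\]
and Theorem~\ref{expansion} is proved.

\section{Finding Nilpotent Subgroups} %%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

It remains to deduce Theorems~\ref{alternative} and~\ref{nilpotent}. By
Lemma~\ref{automatic} a finite dimensional automatic group $G$
satisfies the hypotheses of Theorem~\ref{expansion}. Let $K$ and $M$ be
the resulting constants. Call a subgroup $H$ thin if $\abs{H\cap
B(r)}<(2r)^M$ for all integers $r\ge 1$. Each set $H\cap B(r)$ is
finite, so $H$ is thin if and only if all its finitely generated
subgroups are.

\begin{lemma}\label{not-thin} If $H$ is not thin, then $H$ satisfies
  condition~(\ref{thick}) of Theorem~\ref{alternative}.
\end{lemma}

\begin{proof} For some $r$ the set $S=H\cap B(r)$ has at least $(2r)^M$
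  elements. As $\log\abs S\ge M\log 2\ge 2K$, Theorem~\ref{expansion}
  gives $\log(\abs{SF}/\abs F)\ge K^{-\log^*\abs F}$. The desired
  inequality follows from $e^x\ge1+x$.
\end{proof}

\begin{lemma}\label{fast} If $S$ is as in condition~(\ref{thick}) of
  Theorem~\ref{alternative}, then for all sufficiently large $q$
  \[
  \log\abs{S^q}\ge\tfrac12\,qK^{-2-\log^*q}.
  \]
\end{lemma}

\begin{proof} For large $q$ and all $i\le q$ we have $\abs{S^i}\le\abs
  S^q\le2^{2^q}$, whence $\log^*\abs{S^i}\le2+\log^*q$. Apply the
  condition in turn to $F=\set1,S,\ldots,S^{q-1}$, and use
  $\log(1+x)\ge x/2$ for $0\le x\le1$.
\end{proof}

A finitely generated thin subgroup has polynomial growth, since the
ball of radius $q$ in its own word metric lies in $B(cq)$ for some
constant $c$. By Gromov's theorem~\cite{Gr1} it is virtually nilpotent.
Thus thin subgroups satisfy condition~(\ref{thin}) of
Theorem~\ref{alternative}, and by Lemma~\ref{not-thin} all other
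subgroups satisfy condition~(\ref{thick}). Lemma~\ref{fast} shows that
no subgroup satisfies both. This completes the proof of
Theorem~\ref{alternative}. The same two lemmas show that every finitely
generated subgroup of polynomial growth is thin.

\begin{lemma}\label{elementary-thin} Every elementary amenable subgroup
  of $G$ is thin.
\end{lemma}

\begin{proof} Let $\mathcal E$ be the class of groups $E$ with the
  following property. If $H$ is a subgroup of $G$, $N$ is a thin normal
  subgroup of $H$, and $H/N\cong E$, then $H$ is thin.

  Suppose $E$ is finite or abelian, and let $H$ and $N$ be as above.
  Consider a finite set $Y=Y\inv\subset H\cap B(c)$ which contains $1$.
  The number of cosets of $N$ meeting $Y^q$ is bounded by a polynomial
  in $q$, and each coset contains at most $\abs{N\cap B(2cq)}<(4cq)^M$
  elements of $Y^q$. Hence $Y$ generates a group of polynomial growth,
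  which is thin. It follows that $H$ is thin and $E\in\mathcal E$.

  Applying the defining property twice shows that $\mathcal E$ is
  closed under extensions. It is closed under directed unions because
  a directed union of thin subgroups is thin. By a theorem of
  Chou~\cite{Ch} every elementary amenable group can be built from
  finite and abelian groups by these two operations alone. Thus
  $\mathcal E$ contains all elementary amenable groups, and we finish
  by taking $N=1$.
\end{proof}

Now let $H$ be as in Theorem~\ref{nilpotent}, with finite generating
set $Y=Y\inv$ containing $1$. It suffices to show that $H$ is thin. In
case~(\ref{elementary}) this is Lemma~\ref{elementary-thin}. In the
other two cases suppose $H$ is not thin. Choose $S$ by
Lemma~\ref{not-thin}, and choose $c$ so that $S\subset Y^c$.

In case~(\ref{folner}) there is a constant $j$ such that for each $q$
some nonempty finite $F\subset H$ satisfies $\log^*\abs F\le j+\log^*q$
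and $\abs{yF\setminus F}\le\abs F/q$ for all $y\in Y$. Then
$\abs{sF\setminus F}\le c\abs F/q$ for all $s\in S$, and therefore
\[
K^{-j-\log^*q}\le\frac{\abs{SF}}{\abs F}-1\le\frac{c\abs S}q.
\]
This is false for large $q$. In case~(\ref{growth}) we have
$\log\abs{S^q}\le\log\abs{Y^{cq}}\le cq/\ell(cq)$ for large $q$. As
$K^{\log^*q}=o(\ell(cq))$, Lemma~\ref{fast} gives a contradiction.

Finally, polycyclic subgroups of biautomatic groups are virtually
abelian~\cite{GS}. A finitely generated nilpotent group is polycyclic,
so the last assertion of Theorem~\ref{nilpotent} follows from the
first.

Except in this last step, automaticity has been used only through
Lemma~\ref{automatic}. Theorems~\ref{alternative} and~\ref{nilpotent}
therefore hold for every finite dimensional group with a polynomial
combing, and by~\cite{AB} the word biautomatic in
Theorem~\ref{nilpotent} may be replaced by semihyperbolic.

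\end{document}
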